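# Finite-time blow-up for the Thirring and Soler models

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Thirring model is globally well-posed in one space dimension. We prove that in every dimension $d\ge2$ it has smooth compactly supported data whose solutions blow up in finite time. The same holds for the Soler model with nonlinearity $(\bar\psi\psi)^k\psi$ for every pair $(d,k)\neq(1,1)$. The mass and the sign of the coupling are arbitrary, and the data can be arbitrarily small in any supercritical Sobolev norm.

## 1. Introduction

Let $\alpha_1,\dots,\alpha_d,\beta$ be anticommuting Hermitian matrices with square $I$. For $m\in\mathbb R$ and real $\lambda\ne0$, consider on $\mathbb R^{1+d}$ the Thirring model
$$i\partial_t\psi=(-i\alpha\cdot\nabla+m\beta)\psi+\lambda\Big(|\psi|^2\psi-\sum_j(\psi^*\alpha_j\psi)\alpha_j\psi\Big)\tag{T}$$
and, for an integer $k\ge1$, the Soler model
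$$i\partial_t\psi=(-i\alpha\cdot\nabla+m\beta)\psi+\lambda(\psi^*\beta\psi)^k\beta\psi.\tag{S}$$
Both are Lorentz invariant and conserve the charge $\|\psi\|_{L^2}^2$. The critical Sobolev exponent is $s_c=\frac d2-\frac1{2k}$, with $k=1$ for (T).

These are semilinear symmetric hyperbolic systems. Data in $C_c^\infty$ give a unique smooth solution on a maximal interval $[0,T_*)$, the speed of propagation is one, and the solution is unbounded if $T_*<\infty$ [18].

### Previous results

For two-component spinors in one dimension, both cubic equations are globally well-posed. For (T) this is due to Delgado [10] for regular data and to Candy [4] in the critical space $L^2$. For (S) see Huh [13] and Zhang–Zhao [19].

For $d=2,3$, small critical data give global solutions of the cubic Soler model, by Bejenaru–Herr [2] in the massive case and Bournaveas–Candy [3] in the massless case. Special classes of large data are also known to be global [5, 9, 11], most recently near the nonrelativistic limit (Candy–Herr–Nakanishi [6]).

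Blow-up is known for nonlinearities without gauge invariance [8]. To my knowledge, no blow-up from smooth data was known for (T) or (S) in any dimension. For a class of one-dimensional equations containing massless (S), Huh and Pelinovsky [14] ruled out bounded self-similar blow-up profiles.

### New results

**Theorem 1.** *Consider (T) with $d\ge2$, or (S) with $(d,k)\ne(1,1)$. For every $s<s_c$ and $\varepsilon>0$ there are data $\psi_0\in C_c^\infty(\mathbb R^d)$ with $\|\psi_0\|_{H^s}<\varepsilon$ and $T_*<\varepsilon$.*

Thus the known one-dimensional cubic cases are the only globally regular ones. In particular, the cubic Dirac equation in $3+1$ dimensions blows up. By [2, 3], the range $s<s_c$ is sharp for cubic (S) in $d=2,3$.

Theorem 1 follows from two constructions.

**Theorem 2.** *For $d=2$, $k=1$ and two-component spinors, (T) and (S) coincide. They have a solution with $C_c^\infty$ data and $T_*<\infty$ such that:*

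1. *$\psi$ is smooth on $([0,T_*]\times\mathbb R^2)\setminus\{(T_*,0)\}$, and $\psi\in C([0,T_*];L^2)$;*
2. *$\|\psi(t)\|_{L^\infty}\ge c(T_*-t)^{-5}$ near $T_*$, for some $c>0$;*
3. *$\|\psi(t)\|_{H^s}\to\infty$ as $t\uparrow T_*$, for every $s>0$.*

By (1), the charge does not concentrate. So the continuation criterion behind [4] fails in the plane.

**Theorem 3.** *Let $j\ge0$ and $l\ge1$ be integers with $2j+l\ge3$, and let*
$$W=2m\operatorname{Re}(\bar uv)+\lambda(|u|^2+|v|^2)^j(\operatorname{Re}\bar uv)^l .$$
*The system $i(\partial_t+\partial_x)u=\partial_{\bar u}W$, $\ i(\partial_t-\partial_x)v=\partial_{\bar v}W$ has $C_c^\infty(\mathbb R)$ data with $T_*<\infty$.*

These are the nonlinearities studied in [14]. Theorem 3 includes the cubic model $j=l=1$, whose global regularity is singled out there as a long-standing open problem. The excluded cases are globally regular: see [17] for $l=0$ and [13] for $(j,l)=(0,2)$, while $(0,1)$ is linear.

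We make no claim about stability. For $d\ge3$ we prove that the lifespan is finite, but do not describe the first singularity.

### Method and credit

In a real representation, the planar nonlinearity depends on a determinant. This is the structure behind Galindo's symmetry [12] and the Majorana condition [5, 9]. As a result, a high-frequency beam has no self-interaction at leading order, but it acts on a second beam crossing it by a matrix in $SL(2,\mathbb R)$.

We design a beam that amplifies the next one exponentially and also shapes it into a new amplifier. Three null directions, used cyclically, let us repeat this infinitely often in finite time.

Blow-up through a cascade of successively amplified oscillations was developed for fluids by Córdoba and Martínez-Zoroa [7]. For the unforced Euler equations see [1, 20] and the work of OpenAI discussed in [1]. We also use multiphase geometric optics [15], and we solve backwards from the singular time as in [16]. Theorem 3 uses a different mechanism, in the null coordinates of [4].

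## 2. Reduction of Theorem 1

We prove Theorems 2 and 3 for $|m|\le1$, with $T_*\le1$. The data will have support in a fixed ball and be bounded in each $C^n$, uniformly in $m$.

**Cubic case.** The matrices $\alpha_1,\alpha_2,\beta$ have a two-dimensional invariant subspace $E$ on which they act as the Pauli matrices $\sigma_3,\sigma_1,\pm\sigma_2$. The Hermitian matrix $i\alpha_1\alpha_2\beta$ is $\pm I$ on $E$ and anticommutes with $\alpha_j$ for $j\ge3$. Hence $\psi^*\alpha_j\psi=0$ for $\psi\in E$ and $j\geq3$.

Also $\sum_{j=1}^3(\psi^*\sigma_j\psi)\sigma_j\psi=|\psi|^2\psi$ on $\mathbb C^2$. So for $E$-valued functions of $(t,x_1,x_2)$, both (T) and cubic (S) reduce to the planar equation (S).

**Case $k\ge2$.** Take a two-dimensional subspace on which $(\alpha_1,\beta)=(\sigma_3,\sigma_1)$. For functions of $(t,x_1)$, (S) becomes the system of Theorem 3 with $j=0$, $l=k+1$.

In both cases, multiply the data by a cutoff in the remaining variables $x''$ that equals one for $|x''|\le2$. By finite propagation speed, the new solution agrees with the old one on $x''=0$ as long as both exist. So its lifespan is at most one.

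Finally, if $\psi$ solves the equation with mass $\epsilon m$, then $\epsilon^{-1/(2k)}\psi(t/\epsilon,x/\epsilon)$ solves it with mass $m$. The rescaled lifespan is at most $\epsilon$, and the rescaled data have $H^s$ norm $O(\epsilon^{s_c-s})$ for $0\le s<s_c$. This proves Theorem 1. The same scaling removes the restriction $|m|\le1$ from Theorems 2 and 3.

## 3. The planar setting

### 3.1 A null frame

The planar equation is
$$D\psi=(\pm m+\lambda\psi^*\sigma_2\psi)(-i\sigma_2)\psi,\qquad D=\partial_t+\sigma_3\partial_1+\sigma_1\partial_2.$$
Both $D$ and $-i\sigma_2$ are real. We place the singularity at the origin and work in $t\le0$. Put
$$r_n=\big(\cos\tfrac{2\pi n}3,\sin\tfrac{2\pi n}3\big),\qquad \nu_n=\big(\cos\tfrac{4\pi n}3,\sin\tfrac{4\pi n}3\big).$$
Define coordinates by $(t,x)=\sum_{n=1}^3z_n(1,\nu_n)$, with $z_{n+3}=z_n$. Then $r_n^TDr_n=\partial_{z_n}$. The phases
$$\phi_n=z_{n+1}+z_{n+2}=\tfrac23(t-\nu_n\cdot x)$$
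satisfy
$$\phi_1+\phi_2+\phi_3=2t,\qquad D\phi_n\ge0,\qquad D\phi_1+D\phi_2+D\phi_3=2I.\tag{1}$$
Here $D$ applied to a real scalar function is a symmetric matrix.

Fix $n$, and write $(a,b,c)=(z_n,z_{n+1},z_{n+2})$ and $\psi=u\,r_n+v\,r_{n+1}$. Since $r_1+r_2+r_3=0$,
$$Z:=r_n^TDr_{n+1}=\tfrac12(\partial_c-\partial_a-\partial_b),\qquad Z\phi_n=Z\phi_{n+1}=0.$$
With $u\wedge v=\operatorname{Im}(\bar uv)$ we have $\psi^*\sigma_2\psi=\sqrt3\,u\wedge v$. Pairing the equation with $r_n$ and $r_{n+1}$ gives
$$\partial_au+Zv=Mv,\qquad \partial_bv+Zu=-Mu,\tag{2}$$
where $M=-\frac{\sqrt3}2(\pm m+\sqrt3\lambda\,u\wedge v)$.

Multiply $\psi$ by a constant, conjugate it if necessary, and rename $m$. We may then assume, for every $n$, that
$$M=m+u\wedge v,\qquad |m|\le1.$$
Write the normalized equation as $D\psi=\mathcal N(\psi)$. From now on $u,v$ take values in $\mathbb R^2$, and $\wedge$ is the determinant.

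### 3.2 Scales and tubes

Set
$$\Lambda_n=2^{100^n},\qquad \ell_n=\Lambda_n^{-1},\qquad \rho_n=\ell_{n+1}^3,\qquad\omega_n=\Lambda_{2n}.$$
Thus $\Lambda_{n+1}=\Lambda_n^{100}$. Throughout, $n\ge n_0$ with $n_0$ sufficiently large, and constants are independent of $n$ and $m$.

At level $n$ we write $\Lambda,\Lambda',\Lambda''$ for $\Lambda_n,\Lambda_{n+1},\Lambda_{n+2}$, and similarly for $\ell,\rho,\omega$. Define
$$\Omega_n=\{z_n\ge-6\ell_{n-1},\ \ z_{n+1}\in[-3\ell_n,-2\ell_n],\ \ z_{n+2}\in[-4\ell_{n+1},-\ell_{n+1}]\},$$
$$\Omega_n^*=\Omega_n\cap\{z_n\ge-3\ell_{n-1}\},\qquad Q_n=[-1,1]^3\cap\{z_n\ge-\ell_{n-1}\}.$$

Only consecutive tubes $\Omega_n$ meet. Indeed, on $\Omega_n$ two of the three coordinates are at most $-\ell_{n+1}$, while on $\Omega_i$ with $i\ge n+2$ two are at least $-4\ell_{n+2}$. Also, $\Omega_n\cap\{t\le0\}$ lies within $O(\ell_{n-1})$ of the origin.

### 3.3 Profiles

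A *profile* at level $n$ is a real trigonometric polynomial
$$f=\sum f_{jk}(z)e^{i(j\theta+k\vartheta)}$$
with smooth scalar, vector or matrix coefficients on $Q_n$. (In Sections 3–5, $k$ is just an index.) Its realization is $f^\sharp(z)=f(z,\omega\phi_n,\omega'\phi_{n+1})$.

Given a function $0<w(b)\le1$, put $w_0=1$ and $w_k=w$ for $k\ne0$. Define the Gevrey norm
$$\|f\|_\varrho=\sum_{j,k}e^{|j|+|k|}\sum_{\gamma\in\mathbb N_0^3}\frac{\varrho^{|\gamma|}}{(\gamma!)^2}\sup_{Q_n}\frac{|\partial^\gamma f_{jk}|}{w_k}.$$
For profiles independent of $\vartheta$, the weight plays no role. By Leibniz' rule and $w_kw_{k'}\le w_{k+k'}$, the norm is submultiplicative. Since $\sup_{i\geq0}(i+1)^2x^i\lesssim(1-x)^{-2}$ for $0<x<1$, we have
$$\|\nabla_zf\|_{\tilde\varrho}\lesssim\varrho^{-1}(1-\tilde\varrho/\varrho)^{-2}\|f\|_\varrho\qquad(\tilde\varrho<\varrho).\tag{3}$$
Directly from the definition,
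$$|\partial^\gamma f^\sharp|\le C_\gamma(\omega')^{|\gamma|}\|f\|_\varrho\qquad(\varrho\ge1/\omega').\tag{4}$$

### 3.4 Amplifiers

Fix nonnegative functions $h,\chi$ whose $i$th derivatives are bounded by $C^{i+1}(i!)^2$, such that

- $\operatorname{supp}h\subset[-1,1]$, $\int h^2=1$, and $h\ge\frac12$ on $[-\frac12,\frac12]$;
- $\operatorname{supp}\chi\subset[-4,-1]$, and $\chi=1$ on $[-3,-\frac32]$.

Let $h_n(s)=\Lambda_n^5h(\Lambda_n^{10}s)$, so that $\int h_n^2=1$. Let $\mathbf e_j=(1,0)$ for odd $j$ and $\mathbf e_j=(0,1)$ for even $j$.

A *pattern* of level $n$ is a function
$$A(b,c)=\sum_{j=1}^{2\Lambda+2}q_{n,j}(c)\,h_n(b-b_j)\,\mathbf e_j,$$
where
$$q_{n,j}(c)=\chi(c/\ell')\cdot\begin{cases}\sqrt{5/2},&j\le2\Lambda,\\ \sqrt2\sin(20\Lambda'^2c),&j>2\Lambda,\end{cases}$$
and the intervals $[b_j-\ell^{10},b_j+\ell^{10}]$ are disjoint, increasing, and contained in $[-3\ell,-2\ell]$. We call the summands *gates*.

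An *amplifier* of level $n$ is a function $U_n=u_0^\sharp r_n+v_0^\sharp r_{n+1}$ on $Q_n$ with the following properties. The profiles $u_0,v_0$ are independent of $\vartheta$, have only odd modes in $\theta$, are supported in $\Omega_n$, and satisfy
$$\|u_0\|_{\rho}\le\Lambda^6,\qquad\|v_0\|_{\rho}\le\ell'',\qquad|u_0-\sqrt2A\cos\theta|\le1\tag{5}$$
for some pattern $A$ of level $n$.

The gates have disjoint supports, and $\rho$ is much smaller than the scales on which they vary. Hence $\|A\|_\rho\lesssim\Lambda^5$. In particular, $u_0=\sqrt2A\cos\theta$, $v_0=0$ defines an amplifier.

## 4. Each amplifier creates the next

**Proposition 4.** *Given an amplifier $U_n$, there is a smooth function $V_n$ on $Q_n$ with the following properties.*

**(a)** *$V_n$ is supported in $(\Omega_n\cap\{a\ge-4\ell''\})\cup\Omega_{n+1}$. On $Q_n\cap Q_{n+1}$ it equals an amplifier $U_{n+1}$ of level $n+1$.*

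**(b)** *$|V_n|\le1+\Lambda_{n+1}^6\mathbf 1_{\Omega_{n+1}^*}$ and $|\partial^\gamma V_n|\le C_\gamma\omega_{n+1}^{|\gamma|+1}$.*

**(c)** *$DV_n-\mathcal N(U_n+V_n)+\mathcal N(U_n)=G_n+H_n$, where*
$$\operatorname{supp}G_n\subset\Omega_{n+1}\cap\{b\le-4\ell_n\},\qquad|\partial^\gamma G_n|\le C_\gamma\omega_{n+1}^{|\gamma|+1}4^{-\Lambda_n},$$
$$\operatorname{supp}H_n\subset\Omega_n\cup\Omega_{n+1},\qquad|\partial^\gamma H_n|\le C_\gamma\omega_{n+1}^{|\gamma|+1}2^{-\Lambda_{n+4}}.$$

*Proof.* Let $\Pi$ and $\Pi'$ be the averages in $\theta$ and $\vartheta$, respectively.

**Step 1: linear amplification.** Define real $2\times2$ matrices by
$$B\zeta=-\Pi[(u_0\wedge\zeta)u_0],\qquad B_0\zeta=-(A\wedge\zeta)A.$$
They vanish unless $b\in[-3\ell,-2\ell]$. By (5),
$$\|B\|_\rho\lesssim\Lambda^{12},\qquad\int|B-B_0|\,db\lesssim\int_{-3\ell}^{-2\ell}(|A|+1)\,db\lesssim\ell.\tag{6}$$

Fix $a$, and fix $c\in I':=[-3\ell',-2\ell']$. Let $P(b,b')$ and $P_0(b,b')$ be the propagators of $\partial_b-B$ and $\partial_b-B_0$. An odd gate followed by an even gate, both with $q_{n,j}^2=p$, contributes to $P_0$ the matrix
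$$S_p=\begin{pmatrix}1&0\\p&1\end{pmatrix}\begin{pmatrix}1&-p\\0&1\end{pmatrix}.$$
For $\zeta_*=(1,2)$ we have
$$S_p\zeta_*=(1-2p,\ 2+p-2p^2).$$
In particular $S_{5/2}\zeta_*=-4\zeta_*$, and the other eigenvalue of $S_{5/2}$ is $-1/4$.

We now fix the weight in our norms:
$$w(b)=4^{-\#\{1\le i\le\Lambda:\ b_{2i}>b\}}.$$
It equals $4^{-\Lambda}$ for $b\le-3\ell$ and $1$ for $b\ge-2\ell$. For $b\ge b'$ we have $|P_0(b,b')|\lesssim w(b)/w(b')$, because incomplete pairs of gates and the last pair contribute bounded factors. Duhamel's formula and (6) then give
$$|P(b,b')|\lesssim\frac{w(b)}{w(b')},\qquad|(P-P_0)(b,b')|\lesssim\ell\,\frac{w(b)}{w(b')}.\tag{7}$$

For a profile $f$ that is independent of $\theta$, has only odd modes in $\vartheta$, and is supported in $\Omega_{n+1}$, put
$$\mathcal Gf=\int_{-6\ell}^bP(b,b')f(b')\,db'.$$
This is a profile of the same kind. We claim that
$$\|\mathcal Gf\|_\varrho\lesssim\|f\|_\varrho\qquad(\varrho\le2\rho').\tag{8}$$
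Indeed, $y=\mathcal Gf$ vanishes for $b\le-6\ell$ and satisfies
$$(\partial_b-B)\partial^\gamma y=\partial^\gamma f+\sum_{0\ne\delta\le\gamma}\binom\gamma\delta\partial^\delta B\,\partial^{\gamma-\delta}y.$$
Apply (7), and sum with the weights of the norm over $|\gamma|\le N$. The last term contributes at most $C(\varrho/\rho)\|B\|_\rho=o(1)$ times the truncated norm of $y$. Absorb it and let $N\to\infty$.

**Step 2: the seed.** Define the output vector
$$\mathcal O(a,c)=4^{-\Lambda}P(-2\ell,-3\ell)\zeta_*.$$
Since $\Lambda$ is even, (7) gives
$$\mathcal O=(1-2p,\ 2+p-2p^2)+O(\ell),\qquad p=2\sin^2(20\Lambda'^2c).$$
Differentiating the propagator in $(a,c)$ and using (6) and (7), we get
$$|\nabla\mathcal O|\le C\sup|\nabla B|\le\Lambda'^4.\tag{9}$$

As $p$ runs through $[0,1]$, the first component of $\mathcal O$ changes sign while the second stays above $\frac12$. As $p$ runs through $[1,2]$, the second changes sign while the first stays below $-\frac12$. So on each full interval of monotonicity of $p$, the vector $\mathcal O(0,c)$ meets both coordinate axes at distance at least $\frac12$ from zero.

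The interval $I'$ contains at least $12\Lambda'$ such intervals, each of length $\pi\ell'^2/40$. Using the second, fourth, and so on, choose $c_1<\dots<c_{2\Lambda'+2}$ and real $s_j$ with
$$s_j\,\mathcal O(0,c_j)=\mathbf e_j,\qquad|s_j|\le2.$$
The centres $c_j$ define a pattern $A'(c,a)$ of level $n+1$. Put
$$\sigma(a,c)=\sum_js_j\,q_{n+1,j}(a)\,h_{n+1}(c-c_j),$$
$$g=\sqrt2\cos\vartheta\cdot4^{-\Lambda}\,\Lambda h(\Lambda b+5)^2\,\sigma\,\zeta_*.$$
The seed $g$ is supported in $\Omega_{n+1}\cap\{b\le-4\ell\}$, where $w=4^{-\Lambda}$. Hence
$$\|g\|_{2\rho'}+\|\mathcal Gg\|_{2\rho'}\lesssim\Lambda\Lambda'^5.\tag{10}$$
For $b\ge-2\ell$ we have $\mathcal Gg=\sqrt2\,\sigma\,\mathcal O\cos\vartheta$. By (9), in that region
$$|\mathcal Gg-\sqrt2A'\cos\vartheta|\lesssim\Lambda'^5\Lambda'^4(\ell'^{10}+\ell'')\lesssim\ell'.\tag{11}$$

**Step 3: the profile equations.** Let $\mathcal X$ consist of the $\mathbb R^2$-valued profiles such that

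- only modes with $j+k$ odd occur;
- $f_{jk}$ is supported in $\Omega_n$ if $j\ne0$, and in $\Omega_{n+1}$ if $k\ne0$.

This class contains $u_0,v_0$ and is closed under $(f_1,f_2,f_3)\mapsto(f_1\wedge f_2)f_3$. Let $\mathcal X_0$ be the subclass of profiles vanishing for $a\le-4\ell''$.

We seek $V_n=u^\sharp r_n+v^\sharp r_{n+1}$ with $u,v\in\mathcal X_0$. Let $\Delta_1,\Delta_2\in\mathcal X_0$ be the changes in the two right-hand sides of (2) when $(u_0,v_0)$ is replaced by $(u_0+u,v_0+v)$. We must make the following two quantities small:
$$E_1=(\omega'\partial_\vartheta+\partial_a)u+Zv-\Delta_1,\qquad E_2=(\omega\partial_\theta+\partial_b)v+Zu-\Delta_2-g.$$

Split $u=u_1+u_2$ and $v=v_1+v_2$, with $u_1=\Pi'u$ and $v_1=\Pi v$. There is no $(0,0)$ mode, so $\Pi u_1=\Pi'v_1=0$. For $Y=(u_1,v_1,u_2,v_2)$ define $\mathcal TY$ by
$$\begin{aligned}
u_1^+&=\int_{-4\ell''}^a\Pi'(\Delta_1-Zv_2)\,da',\\
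v_1^+&=\mathcal G\big[g+\Pi(\Delta_2-Zu_2)-Bv_1\big],\\
u_2^+&=(\omega'\partial_\vartheta)^{-1}(1-\Pi')(\Delta_1-Zv-\partial_au),\\
v_2^+&=(\omega\partial_\theta)^{-1}(1-\Pi)(\Delta_2-Zu-\partial_bv).
\end{aligned}$$
This map preserves the splitting. It also preserves $\mathcal X_0$, because $\Omega_n$ is invariant under increasing $a$, and $\Omega_{n+1}$ under increasing $b$. By construction,
$$\begin{aligned}E_1&=\partial_a(u_1-u_1^+)+\omega'\partial_\vartheta(u_2-u_2^+),\\ E_2&=(\partial_b-B)(v_1-v_1^+)+\omega\partial_\theta(v_2-v_2^+).\end{aligned}\tag{12}$$

**Step 4: iteration.** The map $\mathcal T$ loses a derivative, so we iterate it finitely many times with shrinking radius. Put $K=\Lambda_{n+4}$, and let $\varrho_0>\dots>\varrho_{K+1}$ be equally spaced from $2\rho'$ to $\rho'$. By (3), a $z$-derivative costs at most $\Theta:=\Lambda_{n+5}$ in passing from $\varrho_i$ to $\varrho_{i+1}$. Define
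$$[Y]_i=\max\big(\Lambda''^{1/2}\|u_1\|_{\varrho_i},\ 2\|v_1\|_{\varrho_i},\ \omega^{1/2}\|u_2\|_{\varrho_i},\ \omega^{1/2}\|v_2\|_{\varrho_i}\big).$$

Let $Y_0=(0,\mathcal Gg,0,0)$ and $R=\Lambda'^6$. On the ball $[Y-Y_0]_i\le1$, each of $u_0,v_0,u_1,v_1,u_2,v_2$ has norm at most $R/2$. Take two points of this ball at distance $\epsilon$. Denote differences by $\delta$, and measure their images at radius $\varrho_{i+1}$.

We use one observation repeatedly. If a linear or cubic monomial contains a factor $v_0$, $u_2$ or $v_2$, its difference is $O(\epsilon R^2\ell'')$. If it contains $u_1$, its difference is $O(\epsilon R^2\ell''^{1/2})$.

*First component.* Apart from monomials containing $v_0$, $u_2$ or $v_2$, the term $\Delta_1$ equals
$$mv_1+\big((u_0+u_1)\wedge v_1\big)v_1.$$
The average $\Pi'$ kills $mv_1$. The other term is supported in $-4\ell''\le a\le-\ell''$. The integration in $a$ commutes with all derivatives on $\mathcal X_0$, so on this term it gains a factor $3\ell''$. Thus
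$$\|\delta u_1^+\|\lesssim\epsilon(R^2\ell''+\Theta\omega^{-1/2}).$$

*Second component.* The only monomial of $\Delta_2$ containing none of $u_1,v_0,u_2,v_2$ is $-(u_0\wedge v_1)u_0$. Its $\theta$-average is $Bv_1$, which cancels. By (8),
$$\|\delta v_1^+\|\lesssim\epsilon(R^2\ell''^{1/2}+\Theta\omega^{-1/2}).$$

*Last two components.* Since $\omega'\ge\omega$,
$$\|\delta u_2^+\|+\|\delta v_2^+\|\lesssim\epsilon\,\omega^{-1}(R^2+\Theta).$$

Now $R^3\ell''^{1/2}=\Lambda'^{-32}$, and $\omega$ eventually exceeds every fixed power of $\Theta$. Therefore $[\delta\mathcal TY]_{i+1}\le\epsilon/2$.

At $Y_0$ the same computations give $v_1^+=\mathcal Gg$ and
$$\|u_1^+\|\lesssim R^3\ell'',\qquad\|u_2^+\|+\|v_2^+\|\lesssim\omega^{-1}(R^3+\Theta R).$$
So $[\mathcal TY_0-Y_0]_1\le\frac12$. By induction, the iterates $Y_i=\mathcal T^iY_0$ satisfy
$$[Y_i-Y_0]_i\le1,\qquad[Y_{i+1}-Y_i]_{i+1}\le2^{-i-1}\qquad(0\le i\le K).$$
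We define $V_n$ using $Y_K$.

**Step 5: conclusions.** The residual in (c), paired with $r_n$ and $r_{n+1}$, equals $E_1^\sharp$ and $E_2^\sharp+g^\sharp$. Let $G_n$ be the part coming from $g$, and let $H_n$ be the rest. Then (c) follows from the formula for $g$, (4), (12), and $[Y_{K+1}-Y_K]_{K+1}\le2^{-K}$.

For (b), the profiles $u_1,u_2,v_2$ are $o(1)$, and $|v_1|\le\frac12Rw\mathbf 1_{\Omega_{n+1}}$. On $\Omega_{n+1}\setminus\Omega_{n+1}^*$ we have $Rw=R4^{-\Lambda}=o(1)$. The derivative bound follows from (4).

The support statement in (a) holds because $u,v\in\mathcal X_0$. For $b\ge-\ell$ we are outside $\Omega_n$. There $u=u_2$ and $v=v_1$ are independent of $\theta$, have only odd modes, and are supported in $\Omega_{n+1}$. They extend by zero to $Q_{n+1}$. In the next frame,
$$u\,r_n+v\,r_{n+1}=(v_1-u_2)\,r_{n+1}-u_2\,r_{n+2}.$$
Finally, using (11) for the last inequality,
$$\|v_1-u_2\|_{\rho'}\le\Lambda'^6,\qquad\|u_2\|_{\rho'}\le\omega^{-1/2}\le\ell_{n+3},$$
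$$|v_1-u_2-\sqrt2A'\cos\vartheta|\le\tfrac12+o(1).$$
This is (5) at level $n+1$. ∎

## 5. The exact solution

### 5.1 Removing the residual

**Lemma 5.** *Let $\Psi$ be smooth on $[-T_1,0)\times\mathbb R^2$ with bounded support, and put $F=D\Psi-\mathcal N(\Psi)$. Suppose a locally Lipschitz function $\Phi\ge0$ satisfies, almost everywhere and for all $\gamma$ and all $\kappa>0$,*
$$D\Phi\ge0,\qquad|\Psi|^2I\le C(I+D\Phi),$$
$$|\partial^\gamma\Psi|\le C_\gamma e^\Phi,\qquad|\partial^\gamma F|\le C_{\gamma,\kappa}e^{-\kappa\Phi}.$$
*Then for some $T\in(0,T_1]$ there is an exact smooth solution $\Psi+\eta$ on $[-T,0)$, with bounded support, such that $\|\eta(t)\|_{H^j}\le C_j|t|$ for every $j$. Here $T$ and $C_j$ depend only on $T_1$, the constants above and the size of the support.*

*Proof.* For $\tau<0$, solve
$$D\eta=\mathcal N(\Psi+\eta)-\mathcal N(\Psi)-F,\qquad\eta(\tau)=0$$
backwards in time, for as long as $\|\eta(t)\|_{C^2_x}\le1$. We show by induction on $j$ that
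$$\|e^{\kappa\Phi}\nabla_x^j\eta(t)\|_{L^2}\le C_{j,\kappa}|t|\quad\text{for all }\kappa>0,\tag{13}$$
uniformly in $\tau$.

Let $f$ be a spatial derivative of $\eta$ of order $j$, and apply Leibniz' rule to the equation. In each product, all $\eta$-factors except one of highest order have order at most $\lfloor j/2\rfloor\le\max(2,j-3)$. These factors are bounded, either by the $C^2$ assumption or by the induction hypothesis and $H^{j-1}\subset C^{j-3}$. Hence
$$|Df|\le C(1+|\Psi|^2)|f|+\mathcal E,\qquad\mathcal E=C_je^{2\Phi}\sum_{i<j}|\nabla_x^i\eta|+|\nabla_x^jF|.$$
By the induction hypothesis with $\kappa+2$, the norm $\|e^{\kappa\Phi}\mathcal E(t)\|_{L^2}$ is bounded.

The weighted energy identity is
$$\frac12\frac d{dt}\int e^{2\kappa\Phi}|f|^2=\int e^{2\kappa\Phi}\big(\kappa\langle f,(D\Phi)f\rangle+\langle f,Df\rangle\big).$$
For large $\kappa$, the first term absorbs the contribution of $C|\Psi|^2|f|^2$, up to $C|f|^2$. So the right side is at least
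$$-C\|e^{\kappa\Phi}f\|_{L^2}^2-C_{j,\kappa}\|e^{\kappa\Phi}f\|_{L^2}.$$
Gronwall's inequality, applied backwards from $\tau$, gives (13) for large $\kappa$. It follows for all $\kappa$ because $\Phi\geq0$.

By (13) with $j\le4$, we have $\|\eta(t)\|_{C^2}\le C|t|$. Choosing $CT\le\frac12$ closes the bootstrap on $[-T,\tau]$. Now let $\tau\uparrow0$ and extract a limit by Arzelà–Ascoli. The supports stay bounded by finite propagation speed. ∎

### 5.2 Proof of Theorem 2

**The approximate solution.** Start with the explicit amplifier $U_{n_0}$ from Section 3.4 and apply Proposition 4 repeatedly. On $-\ell_{n_0-1}\le t\le0$ put
$$\Psi=U_{n_0}+\sum_{n\ge n_0}V_n.$$
Within this time slab, each term is supported in the interior of its box $Q_n$, so it extends smoothly by zero. The sum is locally finite away from the origin, and at most three of the $V_n$ are nonzero at any point.

The partial sum $\Psi_n=U_{n_0}+\sum_{i<n}V_i$ equals $U_n$ on $\operatorname{supp}V_n$. Indeed, both vanish on $\Omega_{n+1}\setminus\Omega_n$. The set $\Omega_n\cap Q_n$ meets no earlier tube, so there $\Psi_n=V_{n-1}=U_n$ when $n>n_0$. The residuals therefore telescope:
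$$F=F_{n_0}+\sum_{n\geq n_0}(G_n+H_n).$$
Here $F_{n_0}=DU_{n_0}-\mathcal N(U_{n_0})$ is smooth and supported in $\Omega_{n_0}$.

**The weight.** For $t<0$ define
$$\Phi=\sum_{j\ge n_0-2}\Phi_j,\qquad\Phi_j=\Lambda_j^{14}\prod_{i=j-2}^j(\phi_i+4\ell_i)_+.$$
By (1), $\Phi_j$ vanishes unless $t\ge-6\ell_{j-2}$, and on its support each factor is at most $12\ell_{j-2}$. So the sum is locally finite, $0\le\Phi_j\le\Lambda_j^{14}$, and $D\Phi_j\ge0$. We need four further facts.

**(i)** On $\Omega_n^*$, all three factors of $\Phi_n$ are at least $\ell_n/2$. By (1), $D\Phi\ge\frac12\Lambda_n^{12}I$ there.

**(ii)** On $\Omega_n$, every phase is at least $-7\ell_{n-1}$. So $\Phi\ge\Phi_{n-2}\ge\Lambda_{n-2}^{11}$ there.

**(iii)** On $\Omega_n$ we have $\phi_n\le-2\ell_n$. Each $\Phi_j$ with $j\ge n+3$ has a factor with index $i\equiv n\pmod 3$ and $i\ge n+3$, and this factor vanishes. So $\Phi\le2\Lambda_{n+2}^{14}$ there.

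**(iv)** On $\operatorname{supp}G_n$ we have $\phi_n\le-4\ell_n$. In the same way, every $\Phi_j$ with $j\ge n$ vanishes. So $\Phi\le2\Lambda_{n-1}^{14}$ there.

We now check the hypotheses of Lemma 5, noting that $\log\omega_{n+1}=o(\Lambda_{n-2})$. Proposition 4(b) and (i) give $|\Psi|^2I\le C(I+D\Phi)$. Proposition 4(b) and (ii) give $|\partial^\gamma\Psi|\le C_\gamma e^\Phi$.

By (iv), $\Phi=o(\Lambda_n)$ on $\operatorname{supp}G_n$. By (iii), $\Phi=o(\Lambda_{n+4})$ on $\operatorname{supp}H_n$, and $\Phi$ is bounded on $\operatorname{supp}F_{n_0}$. Proposition 4(c) therefore gives $|\partial^\gamma F|\le C_{\gamma,\kappa}e^{-\kappa\Phi}$ for every $\kappa$.

Lemma 5 yields an exact solution $\psi=\Psi+\eta$ on $[-T,0)$. Its data $\psi(-T)$ lie in $C_c^\infty$, with bounds uniform in $|m|\le1$.

**Proof of (1).** Away from the origin, $\Psi$ is smooth up to $t=0$. So is $\eta$, by its $H^j$ bounds and its equation.

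The time slices of $\Omega_n$ have area $O(\ell_n\ell_{n+1})$. So Proposition 4(b) gives $\sum_n\sup_t\|V_n(t)\|_{L^2}<\infty$, and hence $\psi\in C([-T,0];L^2)$.

**Proof of (2).** Let $n$ be large and $-\ell_{n-1}\le t\le0$. Consider the points at time $t$ with
$$|b-b_1|<\tfrac12\ell_n^{10},\qquad-2\ell_{n+1}<c<-\tfrac32\ell_{n+1}.$$
They lie in $(Q_n\cap\Omega_n)\setminus\Omega_{n+1}$. There
$$\psi=\sqrt5\,h_n(b-b_1)\cos(\omega_n\phi_n)\,\mathbf e_1r_n+O(1),\qquad h_n(b-b_1)\ge\tfrac12\Lambda_n^5.\tag{14}$$
Choosing $n$ with $\ell_n\le|t|\le\ell_{n-1}$ gives $\|\psi(t)\|_{L^\infty}\gtrsim|t|^{-5}$.

**Proof of (3).** At $t=0$, take a nonnegative bump $\zeta_n$ of height one on a disc of radius comparable to $\ell_{n+1}$ inside this region. Put $f_n=\zeta_n\cos(\omega_n\phi_n)\mathbf e_1r_n$.

By (14), $\langle\psi(0),f_n\rangle\gtrsim\ell_{n+1}^2$. For $0<s\le1$, Peetre's inequality gives
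$$\|f_n\|_{H^{-s}}\lesssim\omega_n^{-s}\|\zeta_n\|_{H^1}\lesssim\omega_n^{-s}.$$
Since $\omega_n^s\ell_{n+1}^2\to\infty$, we conclude that $\psi(0)\notin H^s$. If $\psi(t)$ were bounded in $H^s$ along a sequence $t\uparrow0$, its $L^2$ limit would lie in $H^s$. This proves (3). ∎

## 6. Proof of Theorem 3

The notation in this section is independent of Sections 3–5.

We prescribe a small, rapidly rotating $u$ on one characteristic. In a rotating and expanding frame, it holds $v$ at a saddle point, so $v$ blows up. On neighbouring characteristics, $v$ falls off the saddle and stops growing.

Put $q=2j+l\ge3$ and $(t,x)=(a+b,a-b)$. After multiplying $(u,v)$ by a constant, and conjugating if necessary, the system is
$$i\partial_au=\partial_{\bar u}W,\qquad i\partial_bv=\partial_{\bar v}W,\qquad\lambda=-2/q,\quad|m|\le1.$$
The nonlinear monomials in the first equation have degree at most $q$ in $v$. Those in the second have degree at least $l$ in $u$ and at most $q-1$ in $v$. So for $|u|\le1$,
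$$|\partial_au|\le C_*(1+|v|)^q,\qquad|\partial_bv|\le1+C_*|u|^l(1+|v|)^{q-1}.\tag{15}$$

For $b<0$ and a small $\mu>0$, set
$$s=-1/b,\qquad A(s)=\big(s^2e^{-(q-2)\mu s}\big)^{1/l},\qquad u=Ae^{is}U,\qquad v=e^{(\mu+i)s}V.$$
With a dot for $\partial_s$ and $\nabla=2\partial_{\bar V}$, the second equation becomes
$$\dot V=-(\mu+i)V+\frac iq\nabla\Big[(|V|^2+\epsilon_1|U|^2)^j(\operatorname{Re}\bar UV)^l\Big]-i\epsilon_2U,\tag{16}$$
where $\epsilon_1=A^2e^{-2\mu s}$ and $\epsilon_2=mAs^{-2}e^{-\mu s}$. For large $s$, the function $A$ decreases, $e^{-q\mu s}\le A\le\frac14$, and $|\epsilon_1|,|\epsilon_2|\le e^{-\mu s}$.

### Step 1: the limiting flow

For $U=1$ and $\epsilon_1=\epsilon_2=0$, equation (16) is
$$\dot V=f(V):=-\mu V-i\nabla E,\qquad E(re^{i\varphi})=\tfrac12r^2-\tfrac1qr^q\cos^l\varphi.$$
Along this flow $\dot E=-\mu r\partial_rE$, which is negative for $0<r<1$. Also $E\ge E(1)$ on the unit circle. So the open set
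$$\mathcal B=\{r<1,\ E<E(1)\}$$
is attracted to the sink $V=0$.

For $\mu=0$, the point $V=1$ is a saddle with eigenvalues $\pm\sqrt{l(q-2)/q}$, of modulus greater than $\frac12$. One unstable branch $\gamma_0(s)$, $s\le0$, lies in $0<r<1$.

For small $\mu$ there is a saddle $V_*=1+O(\mu)$. Its corresponding branch $\gamma_\mu$ depends continuously on $\mu$ and satisfies $|\gamma_\mu(s)-V_*|\le Ce^{s/2}$. We have $E(V_*)=E(1)+O(\mu^2)$ and $\partial_rE(V_*)=0$. Dominated convergence gives
$$E(\gamma_\mu(0))=E(V_*)-\mu\int_{-\infty}^0(r\partial_rE)(\gamma_\mu)\,ds=E(1)-c\mu+o(\mu)$$
with $c>0$. Thus $\gamma_\mu(0)\in\mathcal B$ for small $\mu>0$.

At $V=U=1$ and $\epsilon_1=\epsilon_2=0$, the $U$-derivative of the right side of (16) is the map $X+iY\mapsto il(X+iY/q)$. This is invertible, and it remains so at $V=V_*$ for small $\mu$. Fix $\mu\le1/(200q)$ small enough for all of the above.

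For large $s$, the implicit function theorem gives $U_0(s)=1+O(e^{-\mu s})$, with bounded derivatives of all orders, such that $V\equiv V_*$ solves (16) exactly when $U=U_0$. For bounded $U$ and $V$ it follows that
$$|\dot V-f(V)|\le C\big(e^{-\mu s}|V-V_*|+|U-U_0|\big).\tag{17}$$

Write $V=V_*+\xi e_++\zeta e_-$, where $e_\pm$ are the unstable and stable eigenvectors and $e_+$ points along $\gamma_\mu$. Choose $\delta\in(0,1)$ so small that two things hold on the triangle $\{|\zeta|\le\xi\le\delta\}$:

- The quadratic terms of $f$ contribute at most $\xi/16$ to $\dot\xi$ and to $\dot\zeta$.
- The base $\Sigma=\{\xi=\delta,\ |\zeta|\le\delta\}$ is attracted to $0$.

The second is possible because $\Sigma$ lies strictly on the same side of the local stable manifold as $\gamma_\mu$. By the Hartman–Grobman theorem, its orbits pass arbitrarily close to $\gamma_\mu(0)$ as $\delta\to0$.

Choose $\delta_0\in(0,1)$ so that (16) implies
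$$\frac d{ds}|V|\le-\frac\mu2|V|+Ce^{-\mu s}\qquad(|V|\le\delta_0,\ |U|\le2).\tag{18}$$
Choose $S$ so that the time-$S$ flow of $f$ maps $\Sigma$ into $\{|V|<\delta_0/4\}$. Let $C_0-2$ bound $|V|$ on the triangle and on these orbit segments, and put $C_1=4C_*(1+C_0)^q$.

### Step 2: a characteristic problem

Choose, in this order, $s_0$ large, $\Gamma\geq1$ large, and $a_0>0$ small. Put $b_0=-1/s_0$. On $[-a_0,0]\times[b_0,0)$ prescribe
$$u(0,b)=u^0(b):=Ae^{is}U_0,\qquad V(a,s_0)=V_*-\Gamma a\,e_+.\tag{19}$$
Set $L=\log(1/|a|)$ and $\mathcal R=\min(e^{\mu s},e^{10\mu L})$. Then $\mathcal R^q\le|a|^{-1/20}$.

**Claim.** *Fix $a\in[-a_0,0)$. Suppose that $u(a,\cdot)$ is continuous on an interval $[b_0,b_1]$, $b_1<0$, and satisfies*
$$|u-u^0|\le C_1|a|\mathcal R^q.\tag{20}$$
*Then the solution $v(a,\cdot)$ of the second equation exists on that interval, and $|v|\le C_0\mathcal R$.*

*Proof.* For $s\le10L$, (20) gives
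$$|U-U_0|\le C_1|a|e^{s/100}\le C_1|a|^{9/10}.$$
We follow the orbit through three stages, stopping if $b_1$ is reached.

*Leaving the saddle.* Suppose $V$ is in the triangle and $\xi\ge\Gamma|a|e^{(s-s_0)/4}$. By (17) and the choice of $s_0$ and $\Gamma$, both $\dot\xi$ and $\dot\zeta$ differ from their linear parts by at most $\xi/8$. Hence $\dot\xi\ge3\xi/8$ and $\frac d{ds}|\zeta|\le\xi/8$. So these conditions persist until $V$ reaches $\Sigma$, at a time $s_1\le s_0+4L$.

*Falling into the sink.* By (17) and continuous dependence, $|V|\le C_0$ until the time $s_2=s_1+S\le6L$, and $|V(s_2)|\le\delta_0/2$. Since $s_0$ is large, (18) then gives
$$|V(s)|\le\delta_0e^{-\mu(s-s_2)/2}\qquad(s_2\le s\le10L).$$
In particular $|v|\le e^{8\mu L}$ at $s=10L$.

*Freezing.* For $s\ge10L$, we have $|u|\le3A(10L)$, by (20) and $A(10L)\ge|a|^{1/20}$. As long as $|v|\le2e^{8\mu L}$, (15) gives
$$|\partial_bv|\le1+CL^2e^{-2(q-2)\mu L}e^{8\mu L}=o(e^{8\mu L})\qquad(L\to\infty).$$
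The $b$-interval has length at most one, so the bound $|v|\le2e^{8\mu L}$ persists. ∎

Now fix $b_1<0$. Regard the first equation as an ODE in $a$ with values in $C[b_0,b_1]$, where $v$ is determined by the second equation and (19). It has a local solution near $a=0$, which satisfies (20).

While (20) holds, we have $|u|\le1$. The Claim and (15) then give
$$|u-u^0|\le C_*(1+C_0)^q\int_a^0\mathcal R^q\,da'\le\tfrac12C_1|a|\mathcal R^q.$$
This improves (20), so the solution continues to $a=-a_0$.

Since $b_1$ is arbitrary, we obtain a solution on $[-a_0,0]\times[b_0,0)$ with $|v|\le C_0\mathcal R$. It is smooth there, because the data (19) are smooth. On $a=0$,
$$|v(0,b)|=|V_*|\,e^{\mu/|b|}\longrightarrow\infty\qquad(b\uparrow0).\tag{21}$$

### Step 3: smoothness up to $b=0$

We show by induction on $n$ that, for $a<0$,
$$|\partial_b^n(u-u^0)|\le C_n|a|^{1/2},\qquad|\partial_b^nv|\le C_nL^{C_n}\mathcal R.\tag{22}$$
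Here $C_n$ denotes a generic constant depending on $n$. The case $n=0$ was proved in Step 2.

We have $|\partial_b^nu^0|\le C_ns^{2n}A$, which is bounded. Moreover
$$A^l\mathcal R^{q-2}=s^2\min\big(1,e^{-(q-2)\mu(s-10L)}\big),$$
and therefore
$$\big(s^{2n}A+|a|^{1/2}\big)^l\mathcal R^{q-2}\le C_nL^{C_n}.$$

Differentiate the second equation $n-1$ times in $b$. The last inequality, together with the degrees recorded before (15), gives the bound for $\partial_b^nv$.

Then differentiate the first equation $n$ times in $b$. This gives
$$|\partial_a\partial_b^nu|\le C_nL^{C_n}\mathcal R^q(1+|\partial_b^nu|)\le C_n'|a|^{-1/2}(1+|\partial_b^nu|).$$
Gronwall's inequality in $a$ completes the proof of (22).

So on $a\le a_1<0$, all $b$-derivatives are bounded up to $b=0$. The $a$-derivatives are then bounded inductively, using the first equation for $u$ and Gronwall's inequality in $b$ for $v$. Mixed derivatives are determined by the equations. Hence the solution is smooth on
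$$\big([-a_0,0]\times[b_0,0]\big)\setminus\{(0,0)\}.$$

Let $\tau=\frac12\min(a_0,|b_0|)$. Restrict the solution to the closed spacelike segment $\{a+b=-\tau,\ a,b\le0\}$, and extend it to $C_c^\infty(\mathbb R)$ data. All bounds are uniform in $|m|\le1$.

By finite propagation speed, the solution with these data agrees with ours in the triangle $\{a,b\le0,\ a+b\ge-\tau\}$ for as long as it exists. By (21), its lifespan is at most $\tau$. This proves Theorem 3 and completes the proof of Theorem 1. ∎
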